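# Genus two mutation changes the rank of Floer homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct integral homology spheres, related by a genus two mutation, whose Heegaard Floer homologies, framed instanton homologies and Floer instanton homologies have different ranks. The differences can be made arbitrarily large. This disproves both halves of a conjecture of Baldwin and Sivek. It also shows that the two Lagrangians in the $SU(2)$ character variety of a separating genus two surface do not determine the Floer homology of a 3-manifold.

## 1. Introduction

Let $F$ be the closed oriented surface of genus two and $\tau$ its hyperelliptic involution. If $F$ separates a 3-manifold $Y=Y_1\cup_FY_2$, the *mutant* of $Y$ is $Y^\tau=Y_1\cup_\tau Y_2$. Since $\tau$ acts as $-1$ on $H_1(F)$, the two manifolds have the same homology.

Herald and Kirk [HK] study the $SU(2)$ character variety $\chi(F)\cong\mathbb{CP}^3$ in order to understand the Lagrangians $\chi(Y_i)\to\chi(F)$. The aim, which goes back to the Atiyah–Floer conjecture, is to recover Floer homology from such Lagrangians. The involution $\tau$ acts as the identity on $\chi(F)$, so $Y$ and $Y^\tau$ give the same pair of Lagrangians. This makes the following conjecture natural.

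**Conjecture** (Baldwin–Sivek [BS1, Conjecture 1.28]). *The ranks of $I^\#$ and $\widehat{HF}$ are preserved by genus two mutation.*

The previously known results were these.

* Ruberman [Ru] proved that Floer's instanton homology $I_*$ of homology spheres is mutation invariant over $\mathbb F_2$. The result was stated over $\mathbb Z$, but the integral proof contains an error; see [BS1, Remark 1.29].
* Hanselman, Rasmussen and Watson [HRW] proved that the rank of $\widehat{HF}$ is invariant under genus one mutation. Zibrowius [Zi] proved that $\delta$-graded link Floer homology is invariant under Conway mutation.
* Clarkson [Cl] showed that genus two mutation can change $\mathrm{Spin}^c$-graded $\widehat{HF}$. Moore and Starkston [MS] found genus two mutant knots whose knot Floer homologies have different gradings but equal total rank.

**Theorem A.** *For every $N$ there is an integral homology sphere $Y$ containing a genus two surface such that each of*

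$$\dim\widehat{HF}(Y;\mathbb F_2)-\dim\widehat{HF}(Y^\tau;\mathbb F_2),$$

$$\dim I^\#(Y;\mathbb C)-\dim I^\#(Y^\tau;\mathbb C),$$

$$\dim I_*(Y;\mathbb C)-\dim I_*(Y^\tau;\mathbb C)$$

*has absolute value at least $N$.*

So the conjecture is false in both theories. The integral statement in [Ru], and its extension in the preprint [KMR], cannot be repaired.

Also, none of these three ranks is determined by the maps $\chi(Y_i)\to\chi(F)$. An Atiyah–Floer theorem in characteristic zero for arbitrary splittings must therefore equip the Lagrangians with data that $\tau$ does not preserve. The conjecture for Heegaard splittings is unaffected, since $\tau$ extends over handlebodies. We do not settle the corresponding rank question for knots in $S^3$.

**Outline.** Section 3 constructs a sutured manifold with a symmetry of order three. Its "mutation defect" is $2$ modulo $3$, because only gradings fixed by the symmetry contribute modulo $3$. Section 4 converts it to a link exterior in a homology sphere. Section 5 glues in twist knot exteriors and recovers the sutured rank as a growth rate.

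## 2. Sutured Floer homology

Throughout, $\mathcal S$ denotes either $SFH(\,\cdot\,;\mathbb F_2)$ or $SHI(\,\cdot\,;\mathbb C)$.

A *colouring* of a closed surface is a division into regions $R_+$ and $R_-$ meeting along a multicurve $\gamma$, the sutures. We write $-\Gamma$ for the colouring $\Gamma$ with its colours exchanged. A sutured manifold is a compact oriented 3-manifold with coloured boundary. All our sutured manifolds are balanced: every boundary component carries a suture, and $\chi(R_+)=\chi(R_-)$ in each component.

A *marked surface* $S\subset M$ is a properly embedded surface without closed components, whose two sides are marked $+$ and $-$. We require that $\partial S$ be transverse to $\gamma$, and that the closure of each component of $\partial M\setminus(\gamma\cup\partial S)$ meet $\gamma$. Let $M|S$ be the result of cutting along $S$ and colouring the new faces by their marks. Put

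$$m(S)=\tfrac14|\partial S\cap\gamma|-\tfrac12\chi(S).$$

We use the following known properties.

**(S1)** A product sutured manifold has $\dim\mathcal S=1$. An irreducible sutured manifold has $\mathcal S\ne0$ if and only if it is taut, that is, $R_\pm$ are incompressible and norm-minimizing. The dimension is multiplicative under disjoint union, and under gluing a component of $R_+(M)$ to a component of $R_-(M')$.

**(S2)** A marked surface gives a grading $\mathrm{gr}_S$ of $\mathcal S(M)$ with values in $\{-m(S),-m(S)+1,\dots,m(S)\}$. Exchanging its marks negates the grading. The summand in grading $m(S)$ is isomorphic to $\mathcal S(M|S)$.

Finitely many surfaces give a joint grading, natural under diffeomorphisms. Gradings add under disjoint union. If $\sum a_i[S_i]=0$ in $H_2(M,\partial M)$, then $\sum a_i\,\mathrm{gr}_{S_i}$ is constant. Cutting along a product disc (a disc meeting $\gamma$ twice) preserves the gradings of surfaces disjoint from it. Graded dimensions are unchanged by reversing the orientation of $M$, and by exchanging all colours and all marks.

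**(S3)** Suppose $\partial S$ and $\gamma$ cobound a bigon, and the marked surface $S'$ is obtained by pushing $\partial S$ across it. Then $\mathrm{gr}_S=\mathrm{gr}_{S'}\pm\frac12$. The sign is $+$ exactly when the colour of the bigon equals the mark on its side of $S$.

**(S4)** Suppose three colourings agree outside a disc and meet the disc in the three rotations of a pattern of three parallel arcs. Their groups form an exact triangle, the *bypass triangle*. Its cyclic order is determined by the orientation of the disc and does not depend on the colours. Its maps preserve the gradings of surfaces disjoint from the disc. Maps for disjoint discs commute up to nonzero scalars.

For $SFH$ these properties come from [J1, J2, HKM, EVZ]. For $SHI$, (S1) is in [KM, §§6–7], the gradings are in [Li, GL], (S3) is [Wa, Proposition 4.17], and the bypass triangle is in [BS2]. A uniform account is [LY].

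Those references define gradings when every component of $\partial S$ meets $\gamma$ and $m(S)$ is an integer. A marked surface can be put in this position by finger moves with the sign $+$ in (S3). These moves do not change $M|S$, and (S3) extends the definition to all marked surfaces.

By (S2), cutting along an annulus disjoint from $\gamma$ does not change $\dim\mathcal S$, provided the annulus is a marked surface. If $m(S)=\frac12$, then $\mathcal S(M)$ is the sum of the groups obtained from the two markings of $S$.

**Lemma 2.1.**

(a) *Let $c$ be a curve in $R_+$ or $R_-$ such that the regions on both sides of $c$ reach $\gamma$. Changing the colour of an annular neighbourhood of $c$ doubles $\dim\mathcal S$.*

(b) *If $S$ is a disc meeting $\gamma$ four times, the isomorphism in (S2) can be chosen to preserve the gradings of surfaces disjoint from $S$.*

*Proof.* (a) Cut along a boundary-parallel annulus enclosing the two new sutures. With a suitable marking, this gives the original manifold and a solid torus with four longitudinal sutures. Cutting along a meridian disc shows that the solid torus has dimension two.

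(b) Take the bypass triangle across three of the four strands, next to $\partial S$. In each of the other two terms, $S$ differs from a product disc by one bigon. By (S3), one term lies in grading $\frac12$ and the other in grading $-\frac12$. The bypass maps therefore identify them with the two summands of $\mathcal S(M)$. Cutting along the product discs gives $M|S$ for the two markings. ∎

## 3. A sutured example

### 3.1. The defect

A *piece* is a compact oriented 3-manifold $U$ with one boundary component identified with $F$ and a balanced colouring on the others. A balanced colouring $\Gamma$ of $F$ defines the piece $F\times[0,1]$, coloured on $F\times\{1\}$. We also call this piece $\Gamma$.

For $g\in\{1,\tau\}$ and $\epsilon=\pm$, let $\langle U,U'\rangle_{g,\epsilon}$ be obtained by gluing $U$ by $g$ to the mirror image of $U'$, and multiplying the colours of $U'$ by $\epsilon$. We number the four cases:

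$$\mathrm I=(1,-),\qquad \mathrm{II}=(\tau,+),\qquad \mathrm{III}=(\tau,-),\qquad \mathrm{IV}=(1,+).$$

The *defect* is

$$\delta(U,U')=\sum_{\epsilon=\pm}\Big(\dim\mathcal S\langle U,U'\rangle_{1,\epsilon}-\dim\mathcal S\langle U,U'\rangle_{\tau,\epsilon}\Big).$$

It is unchanged when the colours of either piece are exchanged.

Recall that $\tau$ preserves the isotopy class of every simple closed curve. It exchanges the sides of a nonseparating curve and preserves the sides of a separating one [HS].

**Lemma 3.1.** *If $\Gamma$ is a balanced colouring of $F$, and $U$ is irreducible with $F$ incompressible, then $\delta(\Gamma,U)=\delta(U,\Gamma)=0$.*

*Proof.* If $\Gamma$ has a contractible suture, all the groups vanish by (S1). Otherwise $\tau\Gamma$ is isotopic to $\Gamma$ or to $-\Gamma$, and the terms cancel in pairs. ∎

### 3.2. The construction

Indices in this section lie in $\mathbb Z/3$.

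Let $P$ be a round sphere with three equal discs removed, centred on the equator at longitudes $120^\circ m$. Let $\rho$ be the rotation by $120^\circ$. Let $\Omega\subset P$ be a $\rho$-invariant regular neighbourhood of the three meridian arcs from the north pole to the boundary circles. Arrange that $\Omega$ meets each boundary circle in a half circle.

Choose a round disc $\Delta$ about the north pole such that $\partial\Omega$ divides $\partial\Delta$ into six equal arcs, called *sectors*. The sectors centred at $120^\circ m$ lie in $\Omega$. *Axis $i$* is the diameter of $\Delta$ through longitude $120^\circ i$.

Let $\Omega^i$ be obtained from $\Omega$ by cutting off its $i$th leg inside $\Delta$. It consists of a half disc on boundary circle $i$ and a band joining the other two circles. Its frontier meets $\Delta$ in three parallel arcs perpendicular to axis $i$.

Let $P_1=P$, and let $P_2$ be $P$ with the opposite orientation. Form $F=P_1\cup P_2$ by gluing each boundary circle to its copy **by a half turn**. Call the resulting curves $c_0,c_1,c_2$. The rotation $\rho$ acts on $F$. Choose a $\rho$-invariant hyperbolic metric in which the $c_m$ are geodesics, and take $\tau$ to be its hyperelliptic involution. Then $\tau$ commutes with $\rho$, preserves each $c_m$, and exchanges $P_1$ and $P_2$.

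Define a colouring $\Gamma_{ij}$ of $F$ as follows.

* In $P_1$, colour $\Omega^i$ by $-$ and the rest by $+$.
* In $P_2$, colour $\Omega^j$ by $+$ and the rest by $-$.

The half turn makes the colours match, and the sutures cross each $c_m$ twice. Every row and every column of the array $(\Gamma_{ij})$ is a bypass triple.

Each of the two regions of $\Gamma_{ij}$ is an annulus with a band attached. If $i=j$, both ends of the band lie on one boundary circle, so the regions are pairs of pants and there are three sutures. If $i\ne j$, the regions are punctured tori and there is one separating suture. Put

$$A_i=\Gamma_{ii},\qquad B_i=\Gamma_{i-1,\,i+1}.$$

Now colour $F$ by the same rule using $\Omega$ on both sides. Let $W$ be $F\times[0,1]$ with a 1-handle attached to $F\times\{1\}$ along the two copies $\Delta_1,\Delta_2$ of $\Delta$. Extend the sutures over the handle by six parallel arcs, joining longitude $\varphi$ on $\partial\Delta_1$ to longitude $\varphi-60^\circ$ on $\partial\Delta_2$. This matches the colours, and it joins a sector on axis $i$ to a sector on axis $i+1$.

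Call the resulting piece $Z$. It is $\rho$-invariant. The cocore $D$ of the handle meets the sutures six times.

**Theorem 3.2.** $\delta(Z,Z)\equiv2\pmod3$.

### 3.3. Gradings and triangles

Fix one of the cases I–IV. Let $x$ and $y$ each be $Z$ or one of the $\Gamma_{ij}$. Define $V(x,y)$ to be the summand of $\mathcal S\langle x,y\rangle_{g,\epsilon}$ in grading zero for each copy of $D$ that is present.

The vertical annuli over $c_m$ in the two pieces join to form an annulus $S_m$. Mark it $+$ on the side of $P_1$ in the first piece. The three annuli give $V(x,y)$ a $\mathbb Z^3$-grading $(\mathrm{gr}_0,\mathrm{gr}_1,\mathrm{gr}_2)$. Together with the copies of $D$, they separate the manifold into two parts. By (S2),

$$\sigma=\mathrm{gr}_0+\mathrm{gr}_1+\mathrm{gr}_2$$

is constant on each $V(x,y)$.

**Lemma 3.3.** *In either variable of $V$, there are grading-preserving exact triangles for each row of $(\Gamma_{ij})$, each column, and each triple $\{Z,A_i,B_i\}$. For the triple $\{Z,A_0,B_0\}$, the cyclic orders in the two variables are opposite, and the maps in the two variables commute up to nonzero scalars.*

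*Proof.* Rows and columns are covered by (S4).

Take adjacent sectors $a,b$ of $\partial\Delta_1$ on axes $i$ and $i-1$. They extend to strips along the handle. Consider the bypass triangle across the three strands bounding these strips, placed between $\Delta_1$ and $D$.

In one of the two new colourings, the part of strip $a$ coming from $\Delta_1$ is capped off, and so is the part of strip $b$ coming from $\Delta_2$. The second cap forms a bigon with $\partial D$. Push $D$ across it to obtain a disc $D_0$ meeting the sutures four times.

Mark the side facing $\Delta_1$ with the colour of $a$. By (S3), $\mathrm{gr}_D=\mathrm{gr}_{D_0}-\frac12$, so $\mathrm{gr}_D=0$ is the top grading for $D_0$. Cutting along $D_0$ joins the two remaining sectors of the colour of $a$ in $\Delta_1$, and the two remaining sectors of the colour of $b$ in $\Delta_2$. Strip $b$ ends on axis $i$ of $\Delta_2$, so the result is $\Gamma_{ii}=A_i$.

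In the other new colouring the roles of $a$ and $b$ are exchanged, which gives $\Gamma_{i-1,i+1}=B_i$. These identifications preserve gradings by Lemma 2.1(b).

The last assertion follows from (S4), because the two bypass discs are disjoint and the second piece is mirrored. ∎

### 3.4. Colourings of $F\times I$

The manifold $\langle\Gamma,\Gamma'\rangle_{g,\epsilon}$ is $F\times I$, coloured by $\Gamma$ on the bottom and by $\epsilon\,g\Gamma'$ on the top. We call the vertical annuli created by cutting it *walls*.

Each half disc of $\Omega^i$ is a bigon between the sutures and $c_i$. In (S3), such a bigon contributes

* $-\frac12$ on the bottom;
* $+\frac12$ on the top in cases I and II;
* $-\frac12$ on the top in cases III and IV.

**Lemma 3.4.**

(a) *In each case, $V(x,y)$ and $V(y,x)$ have the same graded dimension, up to negating the grading. The graded dimension of $V(x,A_i)$ is the same in cases I and II, and the same in cases III and IV.*

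(b) *In cases I and II, $\dim V(A_i,A_i)=8$.*

(c) *For $i\ne j$, the group $V(\Gamma_{ij},\Gamma_{ij})$ vanishes in cases II and IV and has dimension two in cases I and III. It lies in grading $(0,0,0)$ in case I, and has $\sigma=-2$ in case III.*

(d) *If $\Gamma\neq A_i$ lies in the row or column of $A_i$, then $\dim V(A_i,\Gamma)=4$ in all four cases.*

(e) *In cases I and II, $V(A_i,A_j)$ vanishes in grading $(0,0,0)$ for $i\ne j$.*

*Proof.* **(a)** For the first assertion, exchange the two pieces, exchange all colours if $\epsilon=-$, and apply (S2).

For the second, it suffices to find an isotopy from $\tau A_0$ to $-A_0$ that preserves each $c_m$. Two sutures of $A_0$ miss $c_0$ and cross each of $c_1,c_2$ once. They and their images under $\tau$ are in minimal position with the $c_m$, so they are isotopic through an isotopy preserving the $c_m$. The third suture is parallel to $c_0$ and forms one bigon on each side of it. The same holds for its image, so these can be matched too. Since $\tau$ exchanges the sides of $c_0$, the resulting colours are opposite.

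**(b)** By (a), consider case I. Cut successively along three vertical annuli parallel to the sutures and lying over the bottom region $R_+$. One component is a product. The other is a product with each of its three sutures tripled. Lemma 2.1(a) gives dimension $8$.

**(c)** Write $\Gamma=\Gamma_{ij}$, and recall that $\tau\Gamma$ is isotopic to $\Gamma$. If $\epsilon=+$, then $R_+$ consists of two punctured tori and is homologous to a vertical annulus. The manifold is not taut, so the group vanishes.

Let $\epsilon=-$. Pushing $S_i$ and $S_j$ across their bigons at both ends makes them disjoint from the sutures. Hence $\mathrm{gr}_i=\mathrm{gr}_j=0$ in case I, and $\mathrm{gr}_i=\mathrm{gr}_j=-1$ in case III. Cutting along these annuli, and then along an annulus parallel to the suture, gives dimension two as in (b).

Let $k$ be the third index. Since $\sigma$ is constant, so is $\mathrm{gr}_k$. The suture meets $c_k$ minimally, so after an isotopy preserving $c_k$ we may take the top colouring to be $-\Gamma$ in both cases. A hyperelliptic involution preserving the suture and $c_k$ preserves the colours and exchanges the sides of $S_k$. Therefore $\mathrm{gr}_k=0$.

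**(d)** The bypass move from $A_i$ to $\Gamma$ reduces the number of sutures from three to one. Its three strands thus lie on distinct sutures $a,c,b$ of $A_i$, in that order. So the suture $s$ of $\Gamma$ can be isotoped to miss $a\cup b$ and to cross $c$ twice.

Let $\Sigma$ be the four-holed sphere obtained by cutting $F$ along $a\cup b$. The curve $s$ separates the two copies of $a$ from the two copies of $b$. Hence $c\cup s$ divides $\Sigma$ into four quadrants with one hole each.

The top and bottom colours agree on exactly one side of $a$. Cut along a vertical annulus parallel to $a$ on that side, marked so that one new wall carries no suture. Near the other wall there are then three parallel sutures. Do the same at $b$.

By Lemma 2.1(a), $\dim V(A_i,\Gamma)$ is four times the dimension for $\Sigma\times I$ with the following sutures: $c$ on the bottom, $s$ on the top, and the cores of the walls in two opposite quadrants. An arc joining the holes in adjacent quadrants, crossing $c\cup s$ once, spans a product disc. Three such discs cut $\Sigma\times I$ to a ball. Thus $\dim V(A_i,\Gamma)\le4$.

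In cases I and II, equality follows from (b) and the triangle for the row or column. Since $\tau\Gamma$ is isotopic to $\Gamma$, the total dimensions in cases III and IV equal those in cases I and II.

**(e)** By (a) and the symmetry $\rho$, it suffices to treat $V(A_0,A_1)$ in case I.

Push $S_0$ across a bigon on the bottom, and $S_1$ across a bigon on the top. The resulting annuli $S_0',S_1'$ have $m=\frac12$, and

$$\mathrm{gr}_0=\mathrm{gr}_{S_0'}-\tfrac12,\qquad \mathrm{gr}_1=\mathrm{gr}_{S_1'}+\tfrac12 .$$

So the summand $\mathrm{gr}_0=\mathrm{gr}_1=0$ is obtained by cutting along $S_0'$, and along $S_1'$ with its marks exchanged. The result is $\Sigma\times I$, where now $\Sigma=P_1\cup_{c_2}P_2$. The walls at $c_0,c_1$ are coloured $+,-$ in $P_1$ and $-,+$ in $P_2$. There are two extra pairs of sutures parallel to walls, which we remove by Lemma 2.1(a).

For $m=0,1$, let $\eta_m\subset P$ be the arc with both ends on boundary circle 2 that runs along the band from circle 2 to circle $m$, goes around circle $m$, and returns. On the bottom, the two bands of $A_0$ end on walls of their own colour at $c_1$. The bottom suture is therefore the union of the two copies of $\eta_1$. Likewise the top suture is the union of the two copies of $\eta_0$. There are no other sutures.

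A half twist of $P$ that exchanges circles 0 and 1, and fixes circle 2 pointwise, takes $\eta_1$ to $\eta_0$. Apply it to both $P_1$ and $P_2$. These have opposite orientations, so we obtain the product of a left and a right half twist on the two sides of $c_2$. This product acts trivially on isotopy classes of nonperipheral curves in a four-holed sphere: the two half twists have inverse images in $PSL_2(\mathbb Z)$ [FM, §2.2.5].

Hence the top and bottom sutures are isotopic. The two colourings agree, because both are determined by the colours of the walls. So $R_+$ has norm two and is homologous to a vertical annulus. The manifold is not taut, and the summand vanishes. ∎

**Lemma 3.5.** *On $V(Z,Z)$ we have $\sigma=0$ in cases I and II, and $\sigma=\pm2$ in cases III and IV.*

*Proof.* The nonzero terms of any triangle in Lemma 3.3 have the same value of $\sigma$.

Fix $i$ and consider the four nonzero groups in Lemma 3.4(d). The two from the row of $A_i$ have the same $\sigma$, as do the two from its column. For $l\ne i$, the triangle for column $l$ contains the nonzero group $V(A_i,\Gamma_{il})$. It therefore contains another nonzero group $V(A_i,\Gamma_{kl})$ with $k\ne i$, which shares a row with $V(A_i,\Gamma_{ki})$. So all four groups have the same value $\kappa$.

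Every $\Gamma_{kl}$ shares a row or column with one of these four colourings. Thus every nonzero $V(A_i,\Gamma_{kl})$ has $\sigma=\kappa$. By the symmetry $\rho$, the value $\kappa$ does not depend on $i$.

Since $B_0=\Gamma_{21}$, the groups $V(A_2,B_0)$ and $V(B_0,B_0)$ lie in one triangle. Lemma 3.4(c,d) gives $\kappa=0$ in case I and $\kappa=-2$ in case III. Lemma 3.4(a) then gives $\kappa=0$ in case II and $\kappa=\pm2$ in case IV.

By Lemma 3.4(a,c), the assertion now holds for every $V(x,y)$ with $x,y\in\{A_0,B_0\}$. The triangles for $\{Z,A_0,B_0\}$ in the two variables give it for $V(Z,Z)$. ∎

### 3.5. Proof of Theorem 3.2

We have $m(D)=1$, and cutting $Z$ along $D$ with either marking gives a colouring of $F$. By Lemma 3.1 and inclusion–exclusion, the summands where some copy of $D$ has grading $\pm1$ contribute zero to the defect. Therefore

$$\delta(Z,Z)=\dim V_{\rm I}(Z,Z)-\dim V_{\rm II}(Z,Z)-\dim V_{\rm III}(Z,Z)+\dim V_{\rm IV}(Z,Z).$$

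The rotation $\rho$ acts on all four manifolds, because it commutes with $\tau$. It preserves the copies of $D$ and permutes the marked annuli cyclically. Modulo $3$, only gradings of the form $(t,t,t)$ contribute. By Lemma 3.5 there are none in cases III and IV, and only $(0,0,0)$ in cases I and II.

Let $V^0(x,y)$ be the summand in grading $(0,0,0)$, and let $n(x,y)$ be its dimension. Then

$$\delta(Z,Z)\equiv n_{\rm I}(Z,Z)-n_{\rm II}(Z,Z)\pmod 3.\tag{1}$$

Work in case I or II, and write $A=A_0$ and $B=B_0=\Gamma_{21}$. By Lemma 3.4(e), $n(A,A_2)=0$. The triangles for row 2 and for $\{Z,A_2,B_2=\Gamma_{10}\}$ give

$$n(A,B)=n(A,\Gamma_{20}),\qquad n(A,Z)=n(A,\Gamma_{10}).$$

The triangle for column 0 has total dimensions $8,4,4$. It is therefore a short exact sequence, and so it is one in each grading. Hence

$$n(A,A)=n(A,B)+n(A,Z).\tag{2}$$

By Lemma 3.4(a), $n$ is symmetric in its two arguments.

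After exchanging the roles of the variables if necessary, the triangles run $A\to B\to Z\to A$ in the second variable and $B\to A\to Z\to B$ in the first. They contain the square

$$\begin{array}{ccc}
V^0(B,Z)&\xrightarrow{\ p\ }&V^0(A,Z)\\
{\scriptstyle q}\big\downarrow&&\big\downarrow\\
V^0(B,A)&\longrightarrow&V^0(A,A),
\end{array}$$

which commutes up to a nonzero scalar. By (2) and its transpose, both maps into $V^0(A,A)$ are injective. So $p$ and $q$ have the same rank $k$. The triangles containing $p$ and $q$ give

$$n(Z,Z)=n(B,Z)+n(A,Z)-2k,\qquad n(B,B)=n(B,Z)+n(B,A)-2k.$$

Subtracting,

$$n(Z,Z)=n(B,B)+n(Z,A)-n(B,A).$$

By Lemma 3.4(a), the last two terms are the same in cases I and II. By Lemma 3.4(c), $n(B,B)$ is $2$ in case I and $0$ in case II. The right side of (1) is therefore $2$. ∎

## 4. A link exterior in a homology sphere

**Proposition 4.1.** *There is a connected sutured manifold $E$, with a separating copy of $F$ in its interior, such that:*

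1. *$\partial E$ consists of tori, each with two parallel essential sutures;*
2. *some Dehn filling of $E$, along slopes meeting each suture once, is an integral homology sphere;*
3. *$\dim\mathcal S(E)\ne\dim\mathcal S(E^\tau)$ for both theories $\mathcal S$.*

*Proof.* **Step 1: a pants decomposition.** Let $G$ be the genus three boundary component of $W$, coloured as in $Z$. The region $R_-$ is a disc in $P_2$ with three bands attached. Band $m$ starts on $c_m$, follows a leg of $\Omega\subset P_1$, crosses the handle, and ends at the adjacent attaching site, at longitude $120^\circ m-60^\circ$.

So $R_-$ is a four-holed sphere. It has three boundary curves $s_0,s_1,s_2$, where $s_m$ crosses $\partial D$ once, crosses $c_m$ once, and misses the other $c_l$. Its fourth boundary curve $s_\infty$ crosses $\partial D$ three times. The arcs of $\partial D\cap R_-$ join the $s_m$ to $s_\infty$. The same description applies to $R_+$.

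Choose curves $d_\pm\subset R_\pm$ that separate $\{s_1,s_2\}$ from $\{s_0,s_\infty\}$ and cross $\partial D$ twice each. Removing annuli around the six curves leaves four pairs of pants:

* $Q_\pm\subset R_\pm$, bounded by $s_1,s_2,d_\pm$;
* $Q'_\pm\subset R_\pm$, bounded by $s_0,s_\infty,d_\pm$.

Let $Z^\flat$ be $W$ with $Q'_+\cup Q'_-$ coloured $+$ and $Q_+\cup Q_-$ coloured $-$. Its sutures are $d_+\cup d_-$, which meet $\partial D$ four times. Cutting along $D$ and applying Lemma 3.1 gives

$$\delta(Z^\flat,Z)=\delta(Z,Z^\flat)=\delta(Z^\flat,Z^\flat)=0.\tag{3}$$

**Step 2: reducing the genus.** Form $X_1$ from $W$ by gluing $Q_+$ to $Q'_-$ by an orientation-reversing map that takes $(s_1,s_2,d_+)$ to $(d_-,s_0,s_\infty)$. Let $Q\subset X_1$ be their common image.

The new boundary component has genus two. It consists of $Q'_+$, $Q_-$ and three annuli, whose cores form $\partial Q$. One annulus joins $Q'_+$ to itself, one joins $Q_-$ to itself, and the third joins $Q'_+$ to $Q_-$. Put one suture in the third annulus, with $Q'_+$ coloured $+$. Then $R_\pm(X_1)$ are punctured tori. Define $X_2$ in the same way, after applying $\rho$ to all the choices.

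Triple the suture, placing copies on both sides of $\partial Q$. This multiplies dimensions by a constant and makes $Q$ a marked surface with $m(Q)=\frac12$. Cutting along $Q$ gives $Z$ for one marking and $Z^\flat$ for the other, up to extra pairs of parallel sutures. By Lemma 2.1(a) and (3), $\delta(X_1,X_2)$ is a positive multiple of $\delta(Z,Z)$. So Theorem 3.2 gives

$$\delta(X_1,X_2)\ne0.\tag{4}$$

**Step 3: homology.** Let $X$ be the union of $X_1$ and the mirror of $X_2$, glued by the identity of $F$. Orient the $s_m$ as the boundary of $R_+$. The gluing in Step 2 imposes the relations $s_1=s_1+s_2$ and $s_2=s_0$ in homology, and adds a free generator. So it kills $s_0,s_2$ in the first copy of $W$, and $s_0,s_1$ in the second.

The double of $W$ along $F$ has $H_1\cong\mathbb Z^6$. The intersection matrix of these four curves with $S_1$, $S_2$ and the two copies of $D$ is unimodular. The curves therefore span a rank four direct summand, and $H_1(X)\cong\mathbb Z^4$. Thus $H_1(X)$ is free, of rank equal to the total genus of $\partial X$.

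Any compact connected oriented 3-manifold with this property can be filled by handlebodies to give a homology sphere. To see this, let $G'$ be a boundary component of positive genus. For each prime $p$, the kernel of $H_1(G';\mathbb F_p)\to H_1(X;\mathbb F_p)$ is isotropic, so the map is nonzero. By Smith normal form, some nonseparating simple curve in $G'$ is primitive in $H_1(X)$. Attaching a 2-handle along it preserves the property and lowers the genus. Repeat, and finally cap off the spheres.

Fix such handlebodies $H_1,H_2$ for the two boundary components of $X$.

**Step 4: torus boundary.** Let $T$ be a punctured torus. The product $T\times[-1,1]$ also fills the coloured boundary of $X_i$, with $T\times\{\mp1\}$ glued to $R_\pm(X_i)$. By Lickorish's theorem, $H_i$ is obtained from this filling by surgery on a link $J_i$ in its interior.

By Myers's theorem [My], we may add a component to $J_i$, to be filled trivially, so that the exterior $K_i$ of $J_i$ in $T\times[-1,1]$ is irreducible and boundary-irreducible. Give $K_i$ the suture $\partial T$, and on each torus two parallel sutures meeting the surgery slope once.

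Then $K_i$ is taut. Indeed, $R_\pm(K_i)$ are incompressible and have norm one. The number of sutures is odd, so a homologous surface has an odd number of essential boundary curves. If its norm were zero, it would contain a compressing disc. Hence $k_i=\dim\mathcal S(K_i)>0$.

Form $E_i$ by gluing $K_i$ to $X_i$ along the two punctured tori only, leaving the annuli around the suture unglued. These two annuli form a torus, on which we put two sutures parallel to $\partial T$. Filling this torus along a slope that meets $\partial T$ once completes the gluing. Let $E$ be the union of $E_1$ and the mirror of $E_2$. It satisfies (1) and (2) of the proposition.

The surface $T\times\{1\}\subset E_i$ has $m=\frac12$. Cutting along it gives $X_i$ and $K_i$ glued along one punctured torus, with a tripled suture. The two markings give opposite colourings; here we use that exchanging the colours of a torus with two sutures is realized by an isotopy. By (S1), (S2) and Lemma 2.1(a),

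$$2\big(\dim\mathcal S(E)-\dim\mathcal S(E^\tau)\big)=\delta(E_1,E_2)=16\,k_1k_2\,\delta(X_1,X_2).$$

This is nonzero by (4). ∎

## 5. Closed manifolds

### 5.1. Closures and exact triangles

Let $Y$ be closed and connected, and let $w$ be a 1-cycle meeting some embedded torus once. Define $h(Y,w)$ as follows.

* If $\mathcal S=SHI$, it is $\frac12\dim I_*(Y;\mathbb C)_w$.
* If $\mathcal S=SFH$, it is the dimension of monopole Floer homology over the mod 2 Novikov field, with the local system determined by $w$.

Extend $h$ multiplicatively to disjoint unions. We use two facts.

**(C1) Excision** [KM, Theorems 3.2 and 7.7]. Suppose two disjoint tori each meet $w$ once, and either lie in different components or do not separate their common component. Cutting along both and regluing crosswise does not change $h$.

**(C2) Closure** [KM, §§5 and 7]. Suppose $\partial M$ is one torus with two parallel essential sutures. Glue in $T\times S^1$ with the circle factor parallel to the sutures, and let $w$ be a nonseparating curve in $T$. Then $h=\dim\mathcal S(M)$. For $SFH$ this also uses its isomorphism with sutured monopole homology [Le, BS3].

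Let $w_0$ be a coordinate circle in $T^3$. Let $r(Y,w)$ denote one of three quantities: $h(Y\#T^3,w+w_0)$ in either theory, or $\dim I_*(Y;\mathbb C)_w$. The last is used only when $Y$ is a homology sphere or $w$ meets a torus once. For a homology sphere with $w=\emptyset$, these are the three dimensions in Theorem A.

The surgery exact triangles [Sc, KMOS] give the following.

**(C3)** If $L\subset Y\setminus w$ is a knot that is null-homologous in $Y$, with meridian $\mu$, then

$$\big|r(Y_1(L),w)-r(Y_0(L),w+\mu)\big|\le r(Y,w).$$

**Lemma 5.1.** *Let $M$ be connected, with boundary consisting of $k$ tori, each with two parallel essential sutures. Let $(\bar M,w)$ be obtained by gluing a copy of $T\times S^1$ to each torus as in (C2). Then $r(\bar M,w)=2\dim\mathcal S(M)$.*

*Proof.* In each copy of $T$, choose a curve $\alpha$ meeting $w$ once. Apply (C1) to the tori $\alpha\times S^1$, $k-1$ times. This replaces the $k$ copies of $T$ by one genus one surface with $k$ boundary circles.

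Write that surface as $T\cup\Pi$, with $\Pi$ planar and $w\subset T$. By (C2),

$$h(\bar M,w)=\dim\mathcal S\big(M\cup(\Pi\times S^1)\big),$$

where the sutures are two circle fibres. Cut successively along $k-1$ vertical annuli that run from $R_+$ to $R_-$ and separate the other boundary circles of $\Pi$ from one another. The result is $M$, so $h(\bar M,w)=\dim\mathcal S(M)$. This proves the lemma for $r=\dim I_*$.

For the other two quantities, note that $T^3=\bar U$, where $U$ is a solid torus with two longitudinal sutures. So $r(\bar M,w)=\dim\mathcal S(M\#U)$. Product discs cut $M\#U$ into $M$ and $S^2\times I$, with one suture on each sphere. The latter is also obtained by cutting the punctured $S^1\times S^2$ along a product disc, so it has dimension two. ∎

### 5.2. Gluing in twist knot exteriors

Let $L_1\cup L_2\cup L_3$ be the Borromean rings. For $m\ge1$ and $t\in\{\infty,0,1\}$, let $N^t_m$ be the exterior of $L_1$ after $1/m$-surgery on $L_2$ and $t$-surgery on $L_3$. Let $\mu,\lambda$ be the meridian and longitude of $L_1$.

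Then $N^1_m$ is the exterior of a twist knot in $S^3$, with meridian $\mu$ and longitude $\lambda$. The manifold $N^\infty_m$ is a solid torus in which $\lambda$ bounds a disc, independently of $m$. We equip $N^0_m$ with the 1-cycle given by the meridian of $L_3$.

**Lemma 5.2.** *Suppose a closed manifold contains $N_m^0$. Replacing it by $T\times S^1$, with circle factor $\mu$ and the 1-cycle of (C2), divides $r$ by $m$.*

*Proof.* Zero surgery on the Borromean rings is $T^2\times(\mathbb R/\mathbb Z)$. The dual knots are $a\times\{0\}$, $b\times\{\frac12\}$ and $\{pt\}\times\mathbb R/\mathbb Z$, where $a,b$ are the coordinate circles of $T^2$. Their product longitudes are the original meridians.

Cut along $T^2\times\{\pm\frac14\}$ and close up each of the two parts separately. One part is the stated replacement. The other is the closure, as in (C2), of a solid torus with two sutures that each meet a meridian $m$ times. That sutured solid torus has dimension $m$ [Li]. Now apply (C1). ∎

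Let $M$ be either $E$ or $E^\tau$ from Proposition 4.1, with $k$ boundary tori. For $\mathbf m=(m_1,\dots,m_k)$, form $M(\mathbf m)$ by gluing $N^1_{m_j}$ to the $j$th torus, with $\mu$ parallel to the sutures and $\lambda$ along the filling slope of Proposition 4.1(2).

A knot exterior has the homology of a solid torus, so $E(\mathbf m)$ is a homology sphere. Its mutant is $E^\tau(\mathbf m)$, which is also a homology sphere.

**Proposition 5.3.** *There are functions $e_j(m_{j+1},\dots,m_k)$, with $e_k$ constant, such that*

$$\left|\frac{r(M(\mathbf m))}{m_1\cdots m_k}-2\dim\mathcal S(M)\right|\le\sum_{j=1}^k\frac{e_j(m_{j+1},\dots,m_k)}{m_j}.$$

*Proof.* Let $Y^{(j)}$ be obtained from $M(\mathbf m)$ by replacing $N^1_{m_i}$ with $N^0_{m_i}$, together with its 1-cycle, for all $i\le j$. Then $Y^{(0)}=M(\mathbf m)$. By Lemmas 5.1 and 5.2,

$$r(Y^{(k)})=2\,m_1\cdots m_k\dim\mathcal S(M).$$

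By (C3), $|r(Y^{(j-1)})-r(Y^{(j)})|$ is at most the value of $r$ on the manifold with the solid torus $N^\infty_{m_j}$ in the $j$th place. This manifold is a homology sphere if $j=1$, and contains a torus meeting the 1-cycle once if $j>1$. It does not depend on $m_j$. By Lemma 5.2, its value of $r$ is $m_1\cdots m_{j-1}$ times a function of $m_{j+1},\dots,m_k$. Sum over $j$ and divide by $m_1\cdots m_k$. ∎

### 5.3. Proof of Theorem A

Choose $m_k\geq N$ large, then $m_{k-1}$, and so on. We can make the right side of Proposition 5.3 less than $\frac12$ for both $E$ and $E^\tau$ and for all three quantities $r$.

Put $Y=E(\mathbf m)$. By Proposition 4.1(3), the integers $2\dim\mathcal S(E)$ and $2\dim\mathcal S(E^\tau)$ differ by at least $2$. Hence

$$|r(Y)-r(Y^\tau)|\ge m_1\cdots m_k\ge N$$

for each of the three quantities. ∎
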